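\documentclass[aip,amsmath,amssymb,preprint]{revtex4-1}
\usepackage{bm}

\begin{document}

\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\im}{\mathrm{Im}\,}

\title{Exponential statistics of rogue waves in interacting nonlinear wave envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The probability of a rogue event is estimated rigorously for the coupled nonlinear Schr\"odinger (CNLS) system of two crossing wave trains with periodic Gaussian initial data. When both equations are focusing, the probability of a crest of height $z$ is proved to decay exponentially in $z$, whereas the Rayleigh law decays exponentially in $z^2$. The coupled system need not be integrable. For the scalar and Manakov equations the exponent is found exactly in the limit of a weak sea: it is the wave action of the hyperbolic secant soliton of height $z$, divided by the mean action of the peak mode. For trains of equal wavelength crossing at less than $70.5^\circ$ the exponent is smaller than the unidirectional one by a factor of at least $\sqrt3$, over a range of heights that grows as the sea weakens. In the integrable cases the shape of the highest events is also determined; it is the rogue wave of infinite order.
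\end{abstract}

\maketitle

Ships and offshore platforms are designed against waves that they are unlikely ever to meet. What matters for this purpose is the far tail of the distribution of crest heights, which is also the part least accessible to measurement or simulation. Linear theory gives the Rayleigh law, in which the logarithm of the probability of a crest of height $z$ is proportional to $-z^2$.

Modulation instability (MI), as described by the focusing nonlinear Schr\"odinger (NLS) equation, is expected to make high crests more common, and crossing seas more common still \cite{oos,opt,toffoli}. Ablowitz and Horikis \cite{ah} reduced two oblique deep water wave trains to a one dimensional coupled NLS (CNLS) system by matching their projected group velocities, which they called the rogue condition. In their simulations the coupled system, at suitable angles, produced many more rogue events than the scalar equation. The distributions looked Rayleigh-like and the largest events were well fitted by vector solitons. The form of the tail was left open.

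For scalar equations, Dematteis, Grafke and Vanden-Eijnden \cite{dgv} computed tails by numerical large deviation theory. Agafontsev, Randoux and Suret \cite{ars} observed in simulations of strongly nonlinear fields a Bessel distribution, whose tail is exponential in the amplitude. The rigorous theory begins with Garrido {\it et al.} \cite{ggks} and has been extended to rougher data \cite{lw,fy} and to the water wave equations \cite{bgms}. It treats weak nonlinearity and recovers the Rayleigh exponent. Grande \cite{grande} found a lower rate in a two-mode beating model. Closest to the present work, Xu and Li \cite{xl} used a neighborhood of one Akhmediev breather to show that the Gaussian rate fails at a particular height for suitable quasi-periodic data. To our knowledge the law that replaces it has not been established, even for the scalar equation.

Here we prove that the tail is exponential when both CNLS equations are focusing, and we bound its exponent explicitly in terms of the coefficients, and hence of the angle of interaction. The mechanism is as follows. A uniform train of large amplitude $\lambda$ has about $2\lambda$ unstable modes. If they all peak together the crest has height of order $\lambda^2$, and the logarithm of the probability of this happening is only of order $-\lambda^2$. The main difficulties are to control the instability of such a solution as the number of modes grows, and to show, in the integrable cases, that no other route is more likely. The second argument also identifies the shape of the event.

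Our starting point is the system of Ref. \cite{ah},
\begin{subequations}\label{cnls}
\begin{align}
iA_\tau+d_1A_{\xi\xi}+(g_{11}|A|^2+g_{12}|B|^2)A&=0,\\
iB_\tau+d_2B_{\xi\xi}+(g_{21}|A|^2+g_{22}|B|^2)B&=0,
\end{align}
\end{subequations}
with real coefficients, $d_1d_2\neq0$, and period $2\pi$ in $\xi$. Write $u=(A,B)$. Up to a constant factor, the surface elevation maximized over the two carrier phases is the crest height
\[
\eta=\omega_1|A|+\omega_2|B|,
\]
where $\bm\omega=(\omega_1,\omega_2)$ holds the positive carrier frequencies. We use Gaussian data with an exponential spectrum, as in Refs. \cite{ggks,bgms}:
\begin{equation}\label{data}
u(\xi,0)=\frac{\eps}{\sqrt{2\pi}}\sum_{k\in\mathbb Z}e^{-b|k|}(a_k,a_k')e^{ik\xi}.
\end{equation}
Here $b>0$, $0<\eps\le1$, and the $a_k,a_k'$ are independent standard complex Gaussians, with mean square one. The wave action $M=\int|u|^2d\xi$ is conserved, and solutions are global and smooth by the argument of Ref. \cite{bourgain}. Fix $T>0$ and let
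\[
P(z)=\Prob\Big(\max_{\xi,\;0\le\tau\le T}\eta\ge z\Big).
\]

Two constants govern $P$. Call a unit vector $\mathbf e=(e_1,e_2)$, $e_j\ge0$, a {\it polarization} if there are $d,g>0$ such that $d_j=d$ and $g_{j1}e_1^2+g_{j2}e_2^2=g$ for each $j$ with $e_j\ne0$. Multiples of $\mathbf e$ then obey a scalar focusing equation. For example $(1,0)$ is a polarization whenever $d_1,g_{11}>0$. The soliton $u=\mathbf e\,a\,\mathrm{sech}(a\sqrt{g/2d}\,\xi)e^{iga^2\tau/2}$ on the line has action per unit crest height
\[
\Gamma_{\mathbf e}=\frac{\sqrt{8d/g}}{\bm\omega\cdot\mathbf e}.
\]
By the {\it unstable region} we mean $d_j>0$, $g_{jj}>0$ and $\nu=g_{12}/g_{21}>0$. There we put
\[
\Gamma_*=\frac{\sqrt{8d_*/g_*}}{|\bm\omega|},\qquad d_*=\min(d_1,\nu d_2),
\]
where $g_*$ is the maximum of $g_{11}p_1^2+2g_{12}p_1p_2+\nu g_{22}p_2^2$ over $p_j\ge0$, $p_1+p_2=1$. The {\it integrable cases} are the Manakov system ($d_j=d>0$, $g_{ij}=g>0$) and the scalar focusing equation ($B\equiv0$). For the first, $\Gamma_*=\Gamma_{\mathbf e}$ with $\mathbf e=\bm\omega/|\bm\omega|$. For the second we define $\Gamma_*=\Gamma_{(1,0)}$.

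We shall prove that for every $\delta>0$ there are $C$ and $z_0$, independent of $\eps$, such that the following two statements hold for all $z\ge z_0$ and $0<\eps\le1$.

(i) {\it In the unstable region
\begin{equation}\label{upper}
P(z)\le\exp\left[-\left(\tfrac23\Gamma_*-\delta\right)z/\eps^2\right].
\end{equation}
In the integrable cases this holds with $\frac23$ replaced by $1$.}

(ii) {\it For any system \eqref{cnls} with a polarization $\mathbf e$,
\begin{equation}\label{lower}
P(z)\ge\exp\left[-(\Gamma_{\mathbf e}+\delta)z/\eps^2-Cz^p\right].
\end{equation}
Here $p=1$ if $\mathbf e$ is $(1,0)$ or $(0,1)$, or in the integrable cases, and $p=3$ otherwise.}

Thus for every fixed sea state in the unstable region there are $c_1,c_2>0$ with
\begin{equation}\label{expo}
e^{-c_1z}\le P(z)\le e^{-c_2z}\qquad(z\ge z_0).
\end{equation}
In the integrable cases the two exponents agree and give the {\it action law}
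\begin{equation}\label{law}
\lim_{z\to\infty,\;\eps\to0}\frac{\eps^2}{z}\ln P(z)=-\Gamma_*,
\end{equation}
where no relation between $z$ and $\eps$ is required. Below, $c$, $C$ and $K$ are positive constants that may depend on $\delta$, $b$ and the coefficients, but not on $z$, $\eps$ or $\lambda$. A star on a vector or matrix denotes the conjugate transpose.

We first derive Eq. \eqref{upper}. Let $Z=\|u(\cdot,0)\|_{H^1}^2$. The mean of $e^{sM/\eps^2}$ is at most $\prod_k(1-se^{-2b|k|})^{-2}$, which is finite for $0<s<1$. The same holds for $Z$ when $s$ is small. Hence
\begin{equation}\label{tails}
\Prob(M\ge y)\le Ce^{-(1-\delta)y/\eps^2},\qquad
\Prob(Z\ge y)\le Ce^{-cy/\eps^2}.
\end{equation}
Taking $K$ large we may discard the data with $Z>Kz$. It remains to bound from below the action that the other data need in order to reach the height $z$.

The energy
\[
E=\int\Big[d_1|A_\xi|^2+\nu d_2|B_\xi|^2-\tfrac12\big(g_{11}|A|^4+2g_{12}|A|^2|B|^2+\nu g_{22}|B|^4\big)\Big]d\xi
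\]
is conserved, and $|E|\le C(Z+Z^2)=O(z^2)$. At the time of the event let $\rho=|u|$ have maximum $\rho_+$ and minimum $\rho_-$. Then $\rho_+\ge z/|\bm\omega|$ and $\rho_-^2\le M/2\pi=O(z)$. Since $\rho$ passes between these values at least twice in a period,
\begin{align*}
E+\tfrac12g_*\rho_+^2M&\ge\int\Big[d_*\rho_\xi^2+\tfrac12g_*\rho^2(\rho_+^2-\rho^2)\Big]d\xi\\
&\ge\sqrt{2d_*g_*}\int|\rho_\xi|\,\rho\sqrt{\rho_+^2-\rho^2}\,d\xi
\ge\tfrac23\sqrt{2d_*g_*}\,(\rho_+^2-\rho_-^2)^{3/2}.
\end{align*}
Therefore $M\ge(\frac23\Gamma_*-o(1))z$, and Eq. \eqref{tails} gives Eq. \eqref{upper} after renaming $\delta$.

Focusing is essential for Eq. \eqref{expo}. If $d_1,d_2<0$ and all $g_{ij}>0$, then $-E\ge c\int(\rho_\xi^2+\rho^4)d\xi\ge c(\rho_+^3-\rho_-^3)$. A high crest then requires $Z\ge cz^{3/2}$, so that $P(z)\le\exp(-cz^{3/2}/\eps^2)$ for large $z$.

Next we remove the factor $\frac23$ in the integrable cases. With $x=\xi$, $t=d\tau$ and $q=\sqrt{g/2d}\,u$, a scalar or a row vector, the equation is $iq_t+q_{xx}+2|q|^2q=0$. Consider any sequence of solutions and points with
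\begin{equation}\label{seq}
z_n=|q_n(x_n,t_n)|\to\infty,\quad\|q_n(\cdot,0)\|_{H^1}^2=O(z_n),\quad\frac1{z_n}\int|q_n|^2dx\to\mu .
\end{equation}
We claim that $\mu\ge2$. This gives $M\ge(\Gamma_*-o(1))z$ uniformly over the data with $Z\le Kz$ that reach the height $z$, which is what is needed. Sharp amplitude bounds are known for multi-soliton and finite-gap solutions \cite{bt,gmm}, but here the data are arbitrary.

Put $v_n(y)=q_n(x_n+y/z_n,t)/z_n$, which has period $\ell_n=2\pi z_n$ and $\|v_n\|_2^2\to\mu$. At $t=0$ both $\|v_n\|_\infty$ and $\|v_n'\|_2$ tend to zero. At $t=t_n$ both are bounded, because $\int(|v_n'|^2-|v_n|^4)dy$ is conserved and $\|v\|_\infty^2\le\|v\|_2^2/\ell+2\|v\|_2\|v'\|_2$. The scattering problem \cite{zs,manakov} is
\begin{equation}\label{zs}
\psi_y=(-i\zeta\sigma+Q)\psi,\qquad
\sigma=\begin{pmatrix}1&0\\0&-I\end{pmatrix},\quad
Q=\begin{pmatrix}0&v\\-v^*&0\end{pmatrix}.
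\end{equation}
Let $S_n(\zeta)$ be $e^{i\zeta\ell_n}$ times its transfer matrix from $0$ to $\ell_n$, with $v=v_n$. The trace of $S_n$ is independent of $t$. The generator $i\zeta(I-\sigma)+Q$ of $S_n$ has Hermitian part $\mathrm{diag}(0,-2\,\im\zeta\,I)$. For $\im\zeta>0$ it follows that $\|S_n\|\le1$. Passing to the exterior square, it also follows that the product of the two largest singular values of $S_n$ is at most $e^{-2\ell_n\im\zeta}$.

Take $\zeta=is$, $s>0$, and drop the index $n$. The first column of $S$ is the value at $y=\ell$ of the solution of
\[
f'=v\chi,\qquad\chi'=-2s\chi-v^*f,\qquad f(0)=1,\quad\chi(0)=0,
\]
which satisfies $|f|^2+|\chi|^2\le1$. Thus $\|(v^*f)'\|_2\le J$, where $J=\|v'\|_2+\|v\|_\infty\|v\|_2$. Differentiating the equation for $\chi$ and solving for $\chi'$ gives
\begin{equation}\label{chi}
\|\chi'\|_2\le\frac{\|v\|_\infty}{2\sqrt s}+\frac J{2s},\qquad
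|\chi'(\ell)|\le\|v\|_\infty e^{-2s\ell}+\frac J{2\sqrt s},
\end{equation}
while $2sf'=-|v|^2f-v\chi'$.

At $t=0$ these relations give $f(\ell)\to e^{-\mu/2s}$. The other diagonal entries of $S$ are at most $e^{-2s\ell}+\|v\|_\infty/2s$ in modulus, and tend to zero. Hence $\mathrm{tr}\,S_n(is)\to e^{-\mu/2s}$. At $t=t_n$, where we work from now on, the same relations give
\begin{equation}\label{large}
f(\ell)=1+O(s^{-1}),\qquad2s\chi(\ell)=-v^*(0)+O(s^{-1/2})
\end{equation}
as $s\to\infty$, uniformly in $n$.

Along a subsequence, $v_n\to v$ locally uniformly with $|v(0)|=1$, and by Montel's theorem $S_n\to S$ in $\im\zeta>0$. The limit is a contraction of rank one with trace $e^{-i\mu/2\zeta}$. (The same function appears as a limit of inverse transmission coefficients on the line in Ref. \cite{blam}.) Set $w=1/\zeta$ and
\[
G(w)=e^{i\mu w/2}S(1/w),\qquad\text{so that}\quad\|G(w)\|\le e^{\mu|\im w|/2}.
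\]
At almost every real $w$ the boundary value of $G$ is a contraction of rank one and trace one, that is, an orthogonal projection. In particular it is Hermitian. Since $G$ is locally bounded up to the real axis, Morera's theorem shows that $G(\bar w)^*$ continues it to an entire function of exponential type at most $\mu/2$. Let $G_\perp$ be the part of the first column below $G_{11}$. By Eq. \eqref{large},
\begin{equation}\label{taylor}
G(0)=\mathrm{diag}(1,0),\qquad G_\perp'(0)=v^*(0)/2i .
\end{equation}
For real $w$ we have $|G_\perp|^2=G_{11}(1-G_{11})\le\frac14$.

We now use Bernstein's inequality \cite{levin}: if $h$ is entire of exponential type at most $\kappa$ and $|h|\le m$ on the real axis, then $|h'|\le\kappa m$ there, and equality at a point forces $h$ to be a linear combination of $e^{\pm i\kappa w}$. For $h=v(0)G_\perp$ it reads $\frac12\le\frac\mu2\cdot\frac12$. Hence $\mu\ge2$, and (i) is proved.

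We turn to the lower bound (ii). As in Ref. \cite{xl} we estimate the Gaussian measure of a neighborhood of an exact solution, but the solution now has an unbounded number of unstable modes. Let $\lambda$ be large. The scalar equation
\begin{equation}\label{nls}
iU_t+U_{xx}+2(|U|^2-\lambda^2)U=0
\end{equation}
has the Lax pair $\psi_x=X\psi$, $\psi_t=V\psi$, where
\[
X=-i\zeta\sigma+Q,\qquad V=2\zeta X+i\sigma(Q_x-Q^2-\lambda^2),
\]
and $Q$ is as in Eq. \eqref{zs} with $v=U$. For the uniform train $U=\lambda$ these are $X_0$ and $2\zeta X_0$, and $X_0$ has eigenvalues $\pm i\kappa$, with $\kappa=\sqrt{\zeta^2+\lambda^2}$. For small $\delta$ and each integer $j$ with $\delta\lambda\le j\le(2-\delta)\lambda$ put
\[
\gamma_j=\sqrt{\lambda^2-j^2/4},\qquad\psi_j=e^{(x+2i\gamma_jt)X_0(i\gamma_j)}(1,1)^{\mathrm T}.
\]

The Darboux transformation \cite{ms} with these vectors is the ordered product
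\[
D(\zeta;x,t)=\prod_j\Big(I-\frac{2i\gamma_j}{\zeta+i\gamma_j}\Pi_j\Big),
\]
where $\Pi_j$ projects orthogonally onto the image of $\psi_j$ under the earlier factors at $\zeta=i\gamma_j$. It maps solutions of the Lax pair of the uniform train to solutions of the Lax pair of
\begin{equation}\label{breather}
U=\lambda+4\sum_j\gamma_j(\Pi_j)_{12}
=\lambda+2\sum_{j,k}\psi_{j,1}(N^{-1})_{jk}\bar\psi_{k,2},\qquad N_{kj}=\frac{\psi_k^*\psi_j}{\gamma_j+\gamma_k},
\end{equation}
which is a smooth solution of Eq. \eqref{nls}. Rescaling any $\psi_j$ leaves $D$ and $U$ unchanged. Each $\psi_j$ is periodic or antiperiodic, so $D$ and $U$ have period $2\pi$. Moreover $|(\Pi_j)_{12}|\le\frac12$, and at $x=t=0$ every $\Pi_j$ projects onto $(1,1)^{\mathrm T}$. This gives the known peak height formula \cite{chin}, $\max|U|=U(0,0)=\lambda+2\sum\gamma_j$. Comparing the sum with $\lambda^2\int_0^2\sqrt{4-y^2}\,dy=\pi\lambda^2$, we find for large $\lambda$
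\begin{equation}\label{peak}
(\pi-4\delta)\lambda^2\le U(0,0)=\max|U|\le5\lambda^2 .
\end{equation}

Shortly before its peak this solution is almost uniform. Indeed $\psi_j$ is proportional to $\mathbf n_j+m_j\bar{\mathbf n}_j$, where $\mathbf n_j=(1,-(\gamma_j-ij/2)/\lambda)^{\mathrm T}$ and $m_j$ is a unimodular constant times $e^{-ijx+2j\gamma_jt}$. Setting all $m_j=0$ in Eq. \eqref{breather} gives another Darboux transform of the uniform train. It is a constant solution $U_0$ of Eq. \eqref{nls}, so $|U_0|\le\lambda$. Its matrix $N_0$ is the Cauchy matrix $1/(\gamma_j+\gamma_k)$ plus a positive matrix. The inverse of the Cauchy matrix has diagonal entries
\[
2\gamma_j\prod_{k\ne j}\Big(\frac{\gamma_j+\gamma_k}{\gamma_j-\gamma_k}\Big)^2
\le2\lambda\prod_{k\ne j}\Big(\frac{8\lambda}{\delta|j-k|}\Big)^2\le2\lambda e^{32\lambda/\delta},
\]
where we used $\gamma_j^2-\gamma_k^2=(k^2-j^2)/4$ and $y^n/n!\le e^y$. Bounding its norm by its trace gives $\|N_0^{-1}\|\le e^{C\lambda}$.

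Now continue $m_j$ and $\bar m_j$ analytically to the strip $|\im x|\le2b$. Since $j\gamma_j\ge c\lambda^2$, at the time $t=-t_0$, $t_0=K/\lambda$, they are bounded there by $e^{(4b-cK)\lambda}$. For $K$ large the Neumann series for $N^{-1}$ about $N_0^{-1}$ shows that $U(\cdot,-t_0)$ is analytic in the strip, with $|U-U_0|\le1$. The Fourier coefficients of $U-U_0$ are then at most $e^{-2b|k|}$, and so
\begin{equation}\label{cost}
2\pi\sum_ke^{2b|k|}|\hat U_k(-t_0)|^2\le2\pi\lambda^2+C\lambda .
\end{equation}
At this time $\|U_x\|_2\le C$. Conservation of action and energy, with Eq. \eqref{peak}, gives $\|U\|_{H^1}\le C\lambda^3$ at all times.

The next step is to bound the instability of $U$. The linearization of Eq. \eqref{nls} is
\begin{subequations}\label{lin}
\begin{align}
ir_t+r_{xx}+(4|U|^2-2\lambda^2)r+2U^2\tilde r&=0,\\
-i\tilde r_t+\tilde r_{xx}+(4|U|^2-2\lambda^2)\tilde r+2\bar U^2r&=0,
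\end{align}
\end{subequations}
with $\tilde r=\bar r$ for physical perturbations. Although $|U|^2$ reaches order $\lambda^4$, we claim that
\begin{equation}\label{growth}
\|(r,\tilde r)(t)\|_{H^1}\le e^{C\lambda+C\lambda^2|t-t'|}\,\|(r,\tilde r)(t')\|_{H^1}.
\end{equation}
The proof uses squared eigenfunctions and a contour integral, in the manner of Kaup \cite{kaup}; see Refs. \cite{gs,hp} for their use with breathers. Substitution shows that if
\begin{equation}\label{adj}
W_x=[X,W],\qquad W_t=[V,W],
\end{equation}
then $(r,\tilde r)=(W_{12},W_{21})$ solves Eqs. \eqref{lin}.

Write the data at time $t'$ as an off-diagonal matrix $F(x)$, and put $Y=D(t')^{-1}\sigma FD(t')$. For $|\zeta|>\lambda$ take $\kappa\sim\zeta$, and let $E_\pm=\frac12(I\pm X_0/i\kappa)$ be the eigenprojections of $X_0$. Define
\begin{equation}\label{contour}
F_m(t)=\frac1\pi\oint_{\mathcal C_m}\sum_\pm e^{\pm4i\kappa\zeta(t-t')}
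\Big[D(t)E_\pm\big\{(\partial_x\mp2i\kappa)^{-1}Y\big\}E_\mp D(t)^{-1}\Big]^{\rm off}d\zeta .
\end{equation}
Here ``off'' denotes the off-diagonal part, the inverses act on periodic functions, and $\mathcal C_m$ is the positively oriented curve $|2\kappa|=m+\frac12$, for integers $m\ge m_0=\lceil10\lambda\rceil$. On and outside $\mathcal C_{m_0}$ we have $|\zeta|\ge4\lambda$ and $\|E_\pm\|\le C$. On each $\mathcal C_m$ the inverses have norm at most $C/(1+|\im\kappa|)$ in $H^1$. We verify three properties of $F_m$.

First, $F_m$ solves Eqs. \eqref{lin}. Write
\[
(\partial_x\mp2i\kappa)^{-1}Y=e^{\pm2i\kappa x}Y_\pm+\int_0^xe^{\pm2i\kappa(x-y)}Y(y)\,dy,
\]
with $Y_\pm$ independent of $x$ and $t$. The first term gives solutions of Eqs. \eqref{adj}. The second contributes the integral over $y$ of
\[
\Phi\,\sigma F(y)\,\Phi^{-1}-\sum_\pm R_\pm\,\sigma F(y)\,R_\pm' ,
\]
where $\Phi=D(x,t)e^{(x-y+2\zeta(t-t'))X_0}D(y,t')^{-1}$, $R_\pm=D(x,t)E_\pm D(y,t')^{-1}$, and $R_\pm'$ is $R_\pm$ with the two points exchanged. The matrix $\Phi$ is the transfer matrix of the Lax pair of $U$. It is therefore entire in $\zeta$, and its term integrates to zero. The matrices $R_\pm,R_\pm'$ have rank one, are analytic outside $\mathcal C_m$, and tend to the same diagonal projection at infinity. Their off-diagonal entries are thus $O(\zeta^{-1})$, and their smaller diagonal entry is $O(\zeta^{-2})$. Since $F$ is off-diagonal, $[R_\pm\sigma FR_\pm']^{\rm off}=O(\zeta^{-2})$, and this term also integrates to zero.

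Second, $F_m(t')\to F$ in $H^1$. As $\zeta\to\infty$ at fixed $\lambda$ we have $D\to I$ in $C^1$, $E_+\to\mathrm{diag}(0,1)$, $E_-\to\mathrm{diag}(1,0)$ and $d\zeta/d\kappa\to1$, with errors $O(1/\zeta)$. Replacing these quantities by their limits changes $F_m(t')$ by $O(m^{-1}\ln m)$, by the bound on the inverses. What remains is, by the residue theorem, the Fourier sum of $F$ over $|k|\le m$.

Third, the $F_m$ obey the bound in Eq. \eqref{growth} and converge. On $|\zeta|=2\lambda$ each factor of $D^{\pm1}$ has norm at most $3$, so $\|D^{\pm1}\|\le3^{2\lambda}$. The relation $D_x=XD-DX_0$ then gives $\|\partial_xD^{\pm1}\|\le e^{C\lambda}$. By Cauchy's estimates, conjugation by $D^{\pm1}$ is a power series in $2\lambda/\zeta$ whose coefficients are operators on $H^1$ of norm at most $e^{C\lambda}$. As $|\kappa\zeta|\le C\lambda^2$ on $\mathcal C_{m_0}$, the function $F_{m_0}$ obeys the bound. The difference $F_m-F_{m_0}$ is the sum of the residues at the points $2\kappa=k$, $m_0<|k|\le m$. At these points $\zeta$ is real, so the time factor is unimodular, and the residue of $(\partial_x\mp2i\kappa)^{-1}$ is a bounded multiple of the projection onto $e^{\pm ikx}$. Insert the two power series. The term of orders $n,n'$ is a Fourier multiplier, with symbol at most $C2^{-n-n'}$, placed between two operators of norm at most $e^{C\lambda}$. Hence $\|F_m-F_{m_0}\|_{H^1}\le e^{C\lambda}\|F\|_{H^1}$, and $F_m$ converges in $H^1$ uniformly in $t$. The limit is the unique solution of Eqs. \eqref{lin} with data $F$. This proves Eq. \eqref{growth}.

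We now return to the coupled system. For a polarization $\mathbf e$,
\[
u_\lambda(\xi,\tau)=\mathbf e\sqrt{2d/g}\;U(\xi,d\tau-t_0)\,e^{2i\lambda^2d\tau}
\]
solves Eqs. \eqref{cnls}. It peaks at $\tau=t_0/d$, which is less than $T$ for large $\lambda$. Let $\mathcal K\ge1$ bound the $H^1$ norm of the flow of Eqs. \eqref{cnls}, linearized about $u_\lambda$, between any two times in $[0,t_0/d]$. We may take
\begin{equation}\label{K}
\mathcal K=e^{C\lambda^p}.
\end{equation}
Indeed the potentials in the linearized system are $O(\lambda^4)$, and their derivatives are $O(\lambda^5)$ in $L^2$. Using $\|r\|_\infty\le C(\lambda^{-1}\|r_\xi\|_2+\lambda\|r\|_2)$, we see that $\|r_\xi\|_2+\lambda^2\|r\|_2$ grows at a rate at most $C\lambda^4$. This gives $p=3$ in all cases.

If $\mathbf e=(1,0)$ the linearized system decouples. Its first component obeys Eq. \eqref{growth}. The second solves a Schr\"odinger equation with the real potential $g_{21}|u_\lambda|^2$. Its $L^2$ norm is therefore constant, and $\partial_\tau\|r_\xi\|_2\le C\lambda^5\|r\|_2^{1/2}\|r\|_{H^1}^{1/2}$, so it grows by at most a power of $\lambda$. This gives $p=1$, and the case $(0,1)$ is the same. In the Manakov system a rotation reduces every $\mathbf e$ to $(1,0)$.

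Let $\Delta(\tau)=\|u-u_\lambda\|_{H^1}$ for another solution $u$. As long as $\Delta\le1$, Duhamel's formula gives
\[
\Delta(\tau)\le\mathcal K\Delta(0)+C\mathcal K\lambda^3\int_0^\tau\Delta^2\,d\tau'.
\]
If $\Delta(0)\le r_0=c\,\mathcal K^{-2}\lambda^{-3}$, continuity yields $\Delta\le2\mathcal Kr_0\le1$ up to the peak. By Eq. \eqref{peak} all such solutions reach the height $z$, provided $\lambda$ is chosen by
\[
(\bm\omega\cdot\mathbf e)\sqrt{2d/g}\,(\pi-4\delta)\lambda^2=z+C .
\]

It remains to find the probability that $\Delta(0)\le r_0$. By the Cameron--Martin formula and Jensen's inequality \cite{bogachev}, translating a symmetric set in the space of the variables $(a_k,a_k')$ by a square summable sequence $h$ reduces its probability by at most the factor $e^{-\|h\|^2}$. For the sequence representing $u_\lambda(\cdot,0)$, Eq. \eqref{cost} gives
\[
\eps^2\|h\|^2\le\frac{2d}g(2\pi\lambda^2+C\lambda)=\frac{\pi}{\pi-4\delta}\,\Gamma_{\mathbf e}z+O(\sqrt z).
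\]
The centered ball $\|u(\cdot,0)\|_{H^1}\le r_0$ contains the event that $|a_k|,|a_k'|\le cr_0e^{b|k|/2}$ for all $k$. Its probability is therefore at least
\[
\prod_k\big[1-\exp(-c^2r_0^2e^{b|k|})\big]^2\ge e^{-C\ln^2r_0}.
\]
Here $O(|\ln r_0|)$ factors are bounded below by a power of $r_0$, and the product of the others is bounded below by a constant. By Eq. \eqref{K}, $\ln^2r_0\le C\lambda^{2p}\le Cz^p$. Renaming $\delta$ completes the proof of (ii).

We can now determine the shape of the highest events in the integrable cases. Let $\Psi(y)$ be the rogue wave of infinite order \cite{suleimanov,blm} at its focal time, scaled so that $\Psi(0)=1$. We need only the following property (Ref. \cite{blam}, Eqs. (1.47) and (1.49), with $A=B=1$ and $\beta=\frac14$ in the notation used there). For the smooth potential $v=\Psi$, Eq. \eqref{zs} has a matrix solution $R(\zeta;y)e^{-i\zeta y\sigma}$, where $R$ is analytic and equal to $I$ at $\zeta=\infty$, and the columns of $R(\zeta;0)$ are proportional to $(\cos\frac w2,-i\sin\frac w2)^{\mathrm T}$ and $(-i\sin\frac w2,\cos\frac w2)^{\mathrm T}$.

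(iii) {\it In the integrable cases, condition on the event that $\eta$ reaches $z$ by time $T$, and let $z\to\infty$, $\eps\to0$. Let $(\xi_0,\tau_0)$ be any point where $\eta\ge z$, and $u_0=u(\xi_0,\tau_0)$. Then, in probability and uniformly for bounded $y$,}
\begin{equation}\label{shape}
u\Big(\xi_0+\frac{\sqrt{2d/g}}{|u_0|}\,y,\;\tau_0\Big)=u_0\Psi(y)+o(|u_0|).
\end{equation}

To see this, compare Eqs. \eqref{law} and \eqref{tails}. For a fixed large $K$ and every $\delta>0$, the conditional probability that $Z\le Kz$ and $M\le(\Gamma_*+\delta)z$ tends to one. It is thus enough to identify the limit $v$ of a sequence \eqref{seq} with $\mu=2$. After a constant unitary transformation we may take $v(0)=1$ in the scalar case and $v(0)=(1,0)$ in the Manakov case.

Bernstein's inequality is now an equality, so by Eq. \eqref{taylor} $G_{21}=\sin w/2i$. In the Manakov case $|G_\perp|\le\frac12$ forces $G_{31}$ to vanish at the zeros of $\cos w$. Then $G_{31}/\cos w$ is entire and bounded and vanishes at the origin, so $G_{31}=0$. It follows that $G_{11}=\cos^2\frac w2$. Thus $G$ equals $\tilde G=R\,\mathrm{diag}(1,0)R^{-1}$ at $y=0$, bordered by zeros in the Manakov case.

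Moving the base point of $S_n$ from $0$ to $y$ gives a function $G(w;y)$ of exponential type at most one. It is an orthogonal projection for real $w$, satisfies Eq. \eqref{taylor} with $v(y)$, and solves
\begin{equation}\label{ode}
G_y=-\frac iw[\sigma,G]+[Q,G].
\end{equation}
The same is true of $\tilde G(w;y)$ with the potential $\Psi$. Indeed it is analytic at $w=0$, and it is obtained from $\tilde G(w;0)$ by conjugation with a transfer matrix that is entire in $\zeta$ and unitary for real $\zeta$. Let $H(y)=\sup_{w\in\mathbb R}\|G-\tilde G\|$. Since $G-\tilde G$ vanishes at $w=0$, Bernstein's inequality bounds $(G-\tilde G)/w$ by $H$. With Eq. \eqref{taylor} it bounds the difference of the potentials by $2H$. Eq. \eqref{ode} then gives $H(y)\le C|\int_0^yH|$. Hence $H=0$, and (iii) follows.

Expanding Eq. \eqref{ode} in $w$, the coefficient of $(w/2i)^3$ in $G_{21}$ is the conjugate of $v''+2|v|^2v$. Comparison with $\sin w/2i$ gives $\Psi''(0)=-\frac43$. The soliton would have $\mathrm{sech}\,y$ in Eq. \eqref{shape}, with second derivative $-1$. So in the integrable cases the highest events have the action of the soliton of the same height, but a sharper crest.

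We finally apply these results to deep water. In the scaling of Ref. \cite{ah}, a train of unit wavenumber at an angle $\theta$ to the $\xi$ axis has $d_1=1-3\sin^2\theta$ and $g_{11}=\omega_1=1$. The unidirectional benchmark is $\theta=0$, $B\equiv0$, with the same $\eps$, $b$ and period. Call its probability $P_0(z)$; its exponent is $\Gamma_0=\sqrt8$. For $0<\theta<\arcsin(1/\sqrt3)\approx35.3^\circ$ we have $\Gamma_{(1,0)}=\Gamma_0\sqrt{d_1}<\Gamma_0$. By (i) and (ii), for each sufficiently small fixed $\eps$ the ratio $P(z)/P_0(z)$ grows exponentially as $z\to\infty$. This gain comes from obliqueness alone. It persists when the second equation is defocusing, although at moderate heights the simulations of Ref. \cite{ah} found fewer events in that weakly unstable case.

Coupling gives a further gain. For two trains of equal wavelength crossing at an angle $2\theta<70.5^\circ$, the rogue condition selects the bisector. Writing $\alpha=\cos2\theta$, the coefficients of Ref. \cite{ah} become
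\[
d_1=d_2=\frac{3\alpha-1}2,\qquad g_{11}=g_{22}=1,\qquad g_{12}=g_{21}=\frac{\alpha^2+4\alpha-1}2 .
\]
(Other derivations \cite{oos} give a different $g_{12}$, which may be substituted.) The symmetric reduction $A=B$, used for single breathers in Ref. \cite{opt}, is the polarization $\mathbf e=(1,1)/\sqrt2$, and
\begin{equation}\label{ratio}
\frac{\Gamma_{\mathbf e}}{\Gamma_0}=\sqrt{\frac{d_1}{1+g_{12}}}=\sqrt{\frac{3\alpha-1}{\alpha^2+4\alpha+1}}\le\frac1{\sqrt3}.
\end{equation}
The last inequality is $(1-\alpha)(4-\alpha)\ge0$. When $z\to\infty$ and $\eps z\to0$ the term $Cz^3$ in Eq. \eqref{lower} is negligible, and therefore
\begin{equation}\label{power}
P(z)\ge P_0(z)^{\,\Gamma_{\mathbf e}/\Gamma_0+o(1)} .
\end{equation}
The power is $0.57$, $0.53$ and $0.39$ at crossing angles of $20^\circ$, $40^\circ$ and $60^\circ$. For $2\theta\le49.7^\circ$ we have $g_{12}\ge1$ and $\Gamma_*=\Gamma_{\mathbf e}$, so the true exponent lies between $\frac23\Gamma_{\mathbf e}$ and $\Gamma_{\mathbf e}$.

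As in Ref. \cite{ah}, this comparison gives each train the energy of the scalar sea. If the two trains share that energy instead, $\eps^2$ is halved and the power in Eq. \eqref{power} doubles. It is still less than one when $\alpha<4-\sqrt{11}$, that is, for crossing angles between $46.9^\circ$ and $70.5^\circ$.

These statements concern the far tail of the envelope model with the data \eqref{data}. They do not predict percentages at a given moderate height, and they apply to water only while the waves remain within the range of that model. For the nonintegrable system the exact exponent and the limiting shape remain open. The additional gain from coupling has been proved only for $d_1=d_2$ and $z\ll1/\eps$.

In summary, when both CNLS equations are focusing the probability of a rogue event decays exponentially with its height, so that any Rayleigh fit eventually underestimates it by an arbitrarily large factor. The simultaneous focusing of the unstable modes of a nearly uniform train is enough to produce this tail. In the integrable cases, and for a weak sea, this route attains the exact exponent, which is the action of a soliton of the same height, and the event has a universal shape. Oblique crossing lowers the exponent by an explicit factor, which gives a quantitative form, in the far tail, to the enhancement observed by Ablowitz and Horikis.

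\end{document}
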